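# Framed Lagrangian cobordisms in a cotangent bundle are finite parametrized spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nadler and Tanaka proved that their ∞-category of Lagrangian cobordisms is stable. For stably framed conical branes in a cotangent bundle $T^*X$, we determine which stable ∞-category it is: that of finite parametrized spectra over $X$. In particular, the coefficient ring of the theory is the sphere spectrum.

## 1. Introduction

Nadler and Tanaka [NT] associate an ∞-category $\mathrm{Lag}_\Lambda(M)$ to an exact symplectic manifold $M$, a subset $\Lambda$, and a choice of tangential structure. Their main theorem is that it is stable. They conjecture that $\mathcal E=\mathrm{End}_{\mathrm{Lag}_{pt}(pt)}(pt)$ is a connective $E_\infty$-ring with $\pi_0=\mathbb Z$ for oriented structures [NT, §1.3]. They also conjecture, for any tangential structure, that $\mathrm{Lag}_X(T^*X)$ is the category of finite $\mathcal E[\Omega X]$-modules [NT, §1.4].

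The best previous results I know are due to Tanaka:

- There is an exact functor to modules over a Fukaya category. It gives a ring map $\mathcal E\to H\mathbb Z$ that is onto on $\pi_0$ [T1, T2].
- Cocores and linking disks generate when $M$ is Weinstein, and the homotopy category of $\mathrm{Lag}_{pt}(pt)$ is symmetric monoidal [T3].

To my knowledge, no nonzero mapping spectrum has been computed, for any tangential structure.

We treat *framed* branes, meaning branes with a trivialized stable Lagrangian Gauss map. This is the initial tangential structure. Throughout, $X$ is a closed connected manifold. Let $\mathrm{Sp}^{\rm fin}_X$ be the smallest stable subcategory of local systems of spectra on $X$ containing the free local system $x_!\mathbb S$. It is the category of finite $\mathbb S[\Omega_xX]$-modules.

**Theorem A.** *There is an equivalence of ∞-categories*
$$\mathsf M:\mathrm{Lag}^{\rm fr}_X(T^*X)\xrightarrow{\ \sim\ }\mathrm{Sp}^{\rm fin}_X .$$
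*It sends the zero section to the constant local system $\mathbb S_X$, and a framed cotangent fibre to a shift of $x_!\mathbb S$.*

The geometric input holds for arbitrary conic supports.

**Theorem B.** *Let $\Lambda\subset T^*X$ be a closed conic set containing the zero section. Then $\mathrm{Lag}^{\rm fr}_\Lambda(T^*X)$ is equivalent to its subcategory in which all objects, cobordisms and higher cobordisms are graphs of differentials of functions.*

**Corollary C.**

1. *$\mathrm{Lag}^{\rm fr}_{pt}(pt)$ is the ∞-category of finite spectra, and $\mathcal E^{\rm fr}\simeq\mathbb S$. In particular, $\mathcal E^{\rm fr}$ is a connective $E_\infty$-ring with $\pi_0=\mathbb Z$.*
2. *$\mathrm{End}(T_x^*X)\simeq\mathbb S[\Omega_xX]$ as ring spectra.*
3. *If $X$ is spin, the base change of $\mathrm{Lag}^{\rm fr}_X(T^*X)$ to $\mathbb Z$ is equivalent to the pretriangulated wrapped Fukaya category of $T^*X$.*
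4. *$\mathrm{Lag}^{\rm fr}_X(T^*X)$ is idempotent complete if and only if $\widetilde K_0(\mathbb Z[\pi_1X])=0$.*

*Proof.* Parts 1 and 2 are immediate. Part 3 follows from Abouzaid's theorem that a fibre generates the wrapped category, with endomorphisms $C_{-*}(\Omega_xX)$ [Ab]. A compact module is finite exactly when its reduced $K_0$-class vanishes [Th], and $K_0(\mathbb S[\Omega X])=K_0(\mathbb Z[\pi_1X])$. This gives part 4. ∎

This proves the framed case of the two conjectures above. Part 4 addresses a question left open in [T3].

**Scope.** The conditions at infinity are left flexible in [NT], and we fix them in §2. As in [T3], primitives have compact support and $T^*\mathbb R^n$ carries the radial Liouville field. We take "non-characteristic" to mean disjoint at infinity from a closed conic set, which implies the condition in [NT]. We do not compute the graded Pin version or treat general $M$. We do not identify the equivalence in part 3 with the continuation functor.

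The proofs use neither holomorphic curves nor the stability theorem of [NT]. Section 3 shows that a brane is determined, up to invertible cobordism, by a compact part of a symplectic reduction. Section 4 exhibits every framed brane as a reduction of a graph. Sections 5 and 6 deduce Theorems B and A.

## 2. The category

### Branes

Let $C$ be a product of compact intervals, possibly a point. One of its coordinates may be designated as the time $t$, with dual coordinate $\tau$. Put $B=X\times C$ and
$$W=T^*B\times T^*\mathbb R^n\ni(b,\xi,u,\sigma),\qquad \lambda=\xi\,db+\tfrac12(\sigma\,du-u\,d\sigma).$$
The time $s$ flow of the Liouville field $Z$ is $\delta_{e^{s/2}}$, where $\delta_\mu(b,\xi,u,\sigma)=(b,\mu^2\xi,\mu u,\mu\sigma)$. Set
$$\rho=\big(|\xi|^2+(|u|^2+|\sigma|^2)^2\big)^{1/2}.$$
Write $Z_H$ for the Liouville field of $\lambda-dH$. It is tangent to a Lagrangian wherever $H$ restricts to a primitive of $\lambda$, and $|Z_H\rho-\rho|=|\{H,\rho\}|$. *Vertical* means tangent to the fibres of $W\to B\times\mathbb R^n$.

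A *brane over $C$* is a properly embedded Lagrangian $P\subset W$ with:

- a compactly supported primitive $f$ of $\lambda|_P$;
- a *framing*, that is, a continuous family of paths of Lagrangian subspaces of $T_pW$ joining $T_pP$ to a subspace transverse to the vertical.

We require these data to be *collared*: near each face of $C$, they are the product of a brane over that face with the zero section of an interval. The faces form the *boundary* of $P$. Outside a compact set, $P$ agrees with a cone $P^\infty\subset\{\rho>0\}$.

Let
$$\mathfrak S=\{\sigma=0,\ \xi_X\in\Lambda,\ \tau\le0\},$$
omitting the last condition if there is no time coordinate. A brane is *admissible* if $P\cap\mathfrak S$ is compact. It is *small* if $|f|<1$.

For a function $F(b,z)$, with $z$ in a vector space, put
$$EF=F-\tfrac12z\cdot\partial_zF.$$
Call $F$ *conical* if, for large $|z|$, it equals a function $F^\infty$ homogeneous of degree two in $z$. The graph $\Gamma_F$ of $dF$ is then a brane, with primitive $EF$ and constant framing. We call these branes *graphs*.

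### Concordances

A *concordance* is an admissible brane over $C\times I$, where $I=[0,1]$ has coordinate $r$ and is not a time direction. Its *ends* lie over $r=0,1$, and its *side* lies over $\partial C\times I$. It is *rel boundary* if its side is a product. The trace of an isotopy of admissible branes is a concordance.

**Lemma 1.**

(a) *Compatible admissible branes over $C\times0$ and $\partial C\times I$ extend to a concordance.*

(b) *If two concordances have the same side and the same initial end, their final ends are concordant rel boundary.*

(c) *An admissible brane with small boundary is concordant rel boundary to a small brane.*

*All three statements hold within graphs, and (a), (b) hold within small branes.*

*Proof.* (a) Take $C=I^k$, and take $\epsilon$ smaller than the collar widths. The collars extend the data over a neighbourhood of the given faces.

Choose $\beta:I\to I$ that vanishes near $0$ and $1$, equals $1$ on $[\epsilon/2,1-\epsilon/2]$, and has $\beta'\ne0$ where $0<\beta<1$. Choose a nondecreasing $\kappa:I\to I$ that is the identity on $[\epsilon/2,1-\epsilon/2]$, is $0$ near $0$, and is $1$ near $1$. Pull back along
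$$(c,r)\mapsto(c,\gamma),\qquad\gamma=\Big(1-\prod_i\beta(c_i)\Big)\kappa(r).$$

Locally this is a pullback along a submersion, so it produces a brane. Indeed, if $\gamma\notin[\epsilon,1-\epsilon]$, the data do not depend on the last coordinate. Otherwise either $\partial_r\gamma\neq0$, or $\partial_{c_i}\gamma\ne0$ for a coordinate $c_i$ lying in a collar, on which the data do not depend.

The coordinate $\tau$ changes only in the time collars. There the data avoid all of $\{\sigma=0,\xi_X\in\Lambda\}$ at infinity. So admissibility is preserved.

(b) Apply (a) over $C\times I$. On the bottom put the initial end times $I$. On the sides put the two concordances and their common side times $I$.

(c) For small $\mu$, the trace of dilation is a concordance from the small brane $\delta_\mu P$ to $P$, with small side. Refill this initial end and side by (a), using small branes, and apply (b). ∎

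### Morphisms

Let $\mathcal L_n$ have as objects the admissible branes over a point. A $k$-cube of morphisms $L_0\to L_1$ consists of a collared length function $\ell:I^k\to[0,\infty)$ and an admissible brane over $I^k\times\mathbb R_t$. The brane must be the product of $L_0$ with the zero section near $\{t\le0\}$, and likewise for $L_1$ near $\{t\ge\ell\}$. Compactness conditions are imposed over bounded time intervals.

Concatenation in time composes a $k$-cube and a $k'$-cube to a $(k+k')$-cube. Geometric realization gives a topological category, hence an ∞-category. This is the enriched form of the construction of [NT], who write down its nerve directly. Lengths can always be increased to a constant, so we suppress them.

By Lemma 1(a), the mapping cubical sets are Kan complexes (see [Ci] for their homotopy theory). A concordance between objects is an equivalence. Indeed, the formula in (a) produces its composite with its reverse, and (b) identifies that composite with the identity.

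So an inclusion of such categories is an equivalence provided that:

(†) every brane of the larger category, with boundary in the smaller, is concordant rel boundary to a brane of the smaller.

In particular, small branes form an equivalent subcategory $\mathcal L_n^{\rm sm}\subset\mathcal L_n$.

### Stabilization

The product of a brane with a cotangent fibre is not conical and has to be bent at infinity (compare [GPS]). We use an explicit formula.

Let $\Psi$ be a smooth convex function equal to $\max(1,t)$ outside $[\frac12,\frac32]$, and put $\psi(y)=\Psi(y^2)^{1/2}$. Then $\psi=1$ for $|y|\le\frac12$, $\psi=|y|$ for $|y|\ge\frac32$, and
$$\psi\ge|y|,\qquad|\psi\psi'|\le|y|,\qquad0\le\psi(\psi-y\psi')\le1.\tag{1}$$
In particular $|\psi'|\le1$, and $y/\psi$ is nondecreasing.

Let $\varepsilon_1,\varepsilon_2,\dots$ be the periodic sequence $+,-,-,+,-,-,\dots$. We regard $s_i=u_i-\varepsilon_i\sigma_i$ as the base coordinates of [NT]. This change of coordinates preserves $\lambda$ and the zero section. The fibre $s_i=0$ becomes the line $\sigma_i=\varepsilon_iu_i$.

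With $\psi_*(y)=\psi(y/2)$, define for small $P$
$$P^\diamond=\big\{\big(\delta_{\psi_*(y)}p,\ y,\ \varepsilon_{n+1}y+2\psi_*\psi_*'f(p)\big):p\in P,\ y\in\mathbb R\big\}\subset W\times T^*\mathbb R .$$
For $|y|\le1$ this is the product of $P$ with the fibre. Its primitive $\psi_*(\psi_*-y\psi_*')f$ is small and compactly supported. Since $|2\psi_*\psi_*'f|\le|y|/2$, the last coordinate vanishes only at $y=0$. So admissibility is preserved.

To frame $P^\diamond$, replace each subspace $T$ in the framing by the unique Lagrangian subspace that contains the $y$-derivative of the parametrization and reduces along $\{dy=0\}$ to $d\delta_{\psi_*}T$.

Stabilization is a strict functor, and we set
$$\mathrm{Lag}^{\rm fr}_\Lambda(T^*X)=\bigcup_n\mathcal L_n^{\rm sm}.$$
It takes $\Gamma_F$ to the graph of
$$F^\diamond=\psi_*^2F(b,u/\psi_*)+\tfrac12\varepsilon_{n+1}y^2.$$
Hence the categories $\mathcal G_n$ of small graphs form a subcategory $\mathcal G=\bigcup_n\mathcal G_n$. This is the subcategory in Theorem B.

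Any iterated stabilization $F(b,u,v)$ of a small conical function $g(b,u)$ satisfies
$$F(b,u,0)=g(b,u),\qquad\varepsilon_{n+i}\,v_i\,\partial_{v_i}F\ge\tfrac12v_i^2\quad\text{for all }i.\tag{2}$$

## 3. A brane is determined by its reduction

In this section we extend branes from $C$ to $\mathbb R^{\dim C}$ by infinite collars, and allow collars to begin far out. A resulting concordance rel boundary is brought back to $C$ by reparametrizing each coordinate, without changing its ends. *Bounded* means that $\rho$ is bounded.

All auxiliary functions are chosen *collared*. This means that for large $|c_i|$ they are independent of $c_i$, and their derivative in the dual coordinate $\xi_i$ vanishes on $\{\xi_i=0\}$. The flow of $Z_H$ then preserves product branes in the collars.

Call a function $H$ *good on* $\{\rho\ge R\}$ if, on that set, it vanishes near $\mathfrak S$ and satisfies $|\{H,\rho\}|\le\rho/2$. Multiplication by a cutoff function of $\rho$ preserves goodness, so we may assume that $H$ has bounded support. Since $Z_H\rho\ge\rho/2$, trajectories starting in $\{\rho\geq R\}$ leave the support in bounded time. They therefore move a bounded distance in the base.

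Let $T$ be a properly embedded collared exact Lagrangian with $T\cap\mathfrak S\subset\{\rho<R\}$. Suppose its primitive equals such an $H$ on $\{R\le\rho\le R+1\}$. Define the *completion* $T^H$ as the union of $T\cap\{\rho\le R\}$ with the forward $Z_H$-orbit of $T\cap\{\rho=R\}$.

The completion is an embedded collared exact Lagrangian. Its primitive is $H$ on $\{\rho\ge R\}$, so has bounded support. It is admissible, because $\mathfrak S\cap\{\rho\ge R\}$ is a union of trajectories.

The next lemma is related to Tanaka's invariance under handle attachment at infinity [T3].

**Lemma 2.** *Let $A$ be a brane with $A\cap\mathfrak S\subset\{\rho<R\}$. Let $H:W\to\mathbb R$ have bounded support, be good on $\{\rho\ge R\}$, and equal the primitive $f$ on $A\cap\{\rho\le R+1\}$. Then $A$ is concordant to $A^H$, with a framing extending that of $A\cap\{\rho\le R\}$.*

*For two branes with the same boundary and the same $R,H$, the concordances can be chosen with the same side.*

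*Proof.* Let $\phi^s$ be the flow of $Z_H$, and put $f'=f-H|_A$. On any given bounded set, $\phi^s(A)=A^H$ for large $s$, and $\phi^s(\operatorname{supp}f')$ has left that set.

Choose $s(r)\ge0$ with $s=1/r$ for $0<r\le\frac12$ and $s=0$ for $r\ge1$. In $W\times T^*\mathbb R$, with new coordinates $(r,\varrho)$, set
$$T=\big(A^H\times\{r\le0,\ \varrho=0\}\big)\ \cup\ \big\{\big(\phi^{s(r)}p,\ r,\ s'(r)e^{s(r)}f'(p)\big):p\in A,\ r>0\big\}.$$
This is a smooth, properly embedded, collared exact Lagrangian, and $T\cap\mathfrak S$ is bounded. For $r>0$ its primitive is $H+e^sf'$, which equals $H-r^2\varrho$ when $r\le\frac12$. It need not be conical, so we complete it.

The forward orbit of $\operatorname{supp}f'$ is closed, conical at infinity, and disjoint from $\mathfrak S\cup\{\rho\le R\}$. Choose $\chi:W\to[0,1]$, dilation invariant at infinity, equal to $1$ on this orbit and to $0$ near $\mathfrak S\cup\{\rho\le R\}$. Let $\kappa$ be a bump function supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $r_0<\frac12$ put
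$$J=-r^2\kappa(r/r_0)\,\varrho\,\chi .$$

Outside a bounded subset of $T$, the primitive equals $J$. Indeed, the part of $T$ over $\operatorname{supp}H$ is bounded, and so is the part where $r\ge r_0/2$ and $f'\ne0$.

The radial function on $W\times T^*\mathbb R$ is $\tilde\rho=(\rho^2+\varrho^2)^{1/2}$. The bracket $\{\chi,\rho\}$ is bounded by homogeneity, and $r^2\kappa(r/r_0)$ has $C^1$-norm $O(r_0)$. Hence $|\{J,\tilde\rho\}|\le O(r_0)\tilde\rho$. So $J$ is good for small $r_0$.

Cut off $J$ and complete $T$ at a large radius. This changes nothing over $|r|\ge r_0$, and gives an admissible Lagrangian with ends $A^H$ and $A$.

It remains to frame it. The part $T|_{r>0}\cong A\times(0,\infty)$ is the interior of the manifold with boundary $T|_{r\ge0}$, and $T|_{r\le0}$ is an external collar. So the inclusion of the end $A$ into $T$ is a homotopy equivalence. This remains true after adjoining $(A\cap\{\rho\le R\})\times\mathbb R$ to $A$. The framing therefore extends from this union over $T$, and then over the completion. We make these extensions inductively over the faces.

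For two branes, use the same $\chi$, $r_0$ and cutoffs, and the same framings on the sides. ∎

Now add variables $(v,\eta)\in T^*\mathbb R^k$, and let $\zeta_\epsilon(v,\eta)=(\epsilon v,\eta/\epsilon)$. This map preserves $\lambda$, $\mathfrak S$ and the vertical.

For a Lagrangian subspace $T\subset T_pW$, let $\mathcal A(T)$ be the space of Lagrangian subspaces of $T_pW\oplus T^*\mathbb R^k$ that are transverse to $\{\eta=0\}$ and have reduction $T$. As $\epsilon\to0$, the maps $\zeta_\epsilon$ contract $\mathcal A(T)$ to $T\oplus\{v=0\}$. Thus a brane with transverse reduction $P$ *induces* a framing of $P\times\{v=0\}$.

**Proposition 3.** *Given an admissible brane $P\subset W$ and $k\geq 0$, there is $R_1$, with $P\cap\mathfrak S\subset\{\rho<R_1\}$, having the following property. Let $A_0,A_1\subset W\times T^*\mathbb R^k$ be admissible branes with the same boundary. Suppose that:*

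1. *over $\{\rho\le R_1\}\subset W$, each $A_i$ meets $\{\eta=0\}$ transversally, and the intersection projects diffeomorphically onto $P$, preserving primitives;*
2. *over this region, the induced framings are homotopic rel boundary;*
3. *each $A_i\cap\mathfrak S$ lies over this region.*

*Then $A_0$ and $A_1$ are concordant rel boundary.*

*Proof.* Put $A_*=P\times\{v=0\}$. Extend $f$ to a function $H_0$ on $W$ with bounded support. Let $H=H_0\chi(v)$, where $\chi$ is a bump function equal to $1$ near $0$.

On $\operatorname{supp}H$ the variables $\xi,u,\sigma,v$ are bounded. So $\operatorname{supp}H\cap\mathfrak S$ is bounded and $\{H,\rho\}=O(\sqrt\rho)$. Choose $R$ so that $H$ is good on $\{\rho\ge R\}$ and $A_*\cap\mathfrak S\subset\{\rho<R\}$. Put $R_1=R+5$.

On $A_i$, the coordinate $v$ is bounded wherever $\xi,u,\sigma,\eta$ are. Otherwise $A_i^\infty$ would contain a point with $\xi=u=\sigma=\eta=0$, and such a point lies in $\mathfrak S$.

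By hypothesis 1, the relevant part of $A_i$ near $\{\eta=0\}$ is therefore parametrized as $(w(p,\eta),v(p,\eta),\eta)$, with $p\in P$ and $w(p,0)=p$. For small $\epsilon$, all of $\zeta_\epsilon A_i\cap\{\rho\le R+4\}$ is then parametrized by
$$\big(w(p,\epsilon\eta),\ \epsilon v(p,\epsilon\eta),\ \eta\big).$$
This converges smoothly to $A_*$ as $\epsilon\to0$, together with its primitive.

In a collared Weinstein neighbourhood of $A_*$, this piece is the graph of $dh_i$ for a $C^\infty$-small function $h_i$, normalized by the primitives. Deform $h_i$ to zero on $\{\rho\le R+2\}$, using a fixed cutoff supported in $\{\rho\le R+3\}$. This creates no intersection with $\mathfrak S$ in $\{\rho\ge R\}$.

Both branes now equal $A_*$ on $\{\rho\le R+1\}$. Lemma 2 makes each concordant to $A_*^H$. All the steps agree on the common boundary, and the two final framings are homotopic rel boundary by hypothesis 2. Lemma 1(b) finishes the proof. ∎

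## 4. Generating functions

Write $x=(b,u)$. For a function $F(x,v)$, the *fibre-critical set* $\{\partial_vF=0\}$ maps to $W$ by $(x,\partial_xF)$. We say $F$ *generates* $P$ if this set is cut out transversally and maps diffeomorphically onto $P$, with $EF=f$. The letter $z$ always denotes all the variables other than $b$.

Suppose $P=\Gamma_g$ and $F=g+q(v)$ near $\partial B$, with $q$ a nondegenerate quadratic form. Call $(F,q)$ *compatible with the framing* if $\Gamma_F$ and $P\times\Gamma_q$ induce framings that are homotopic rel boundary. This condition is invariant under deformation of the germ of $F$ along its fibre-critical set. It is also invariant under adding the same nondegenerate form in new variables to $F$ and $q$.

**Theorem 4.** *Let $n\ge1$, and let $P$ be a brane equal to a graph $\Gamma_g$ near $\partial B$. Then $P$ has a generating function $F$, equal to $g+q$ near $\partial B$, with $(F,q)$ compatible with the framing. Moreover $F=F^\infty+K$, where:*

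- *$K$ and $dK$ are bounded;*
- *$F^\infty$ is $C^1$ and homogeneous of degree two;*
- *every fibre-critical point of $F^\infty$ with $z\ne0$ maps into $P^\infty$.*

Step 1 below is a relative form of the Giroux–Latour theorem [Gi, La]. Step 2 adapts the doubling method of Guillermou [Gu] and Abouzaid–Courte–Guillermou–Kragh [ACGK]. Related existence and classification results appear in [Kr, Li, CS]. We need conical ends, prescribed boundary values and a prescribed framing simultaneously, so we give a full proof.

We begin with a form of the Sikorav–Chekanov composition formula [Si, Ch]. Call a $C^1$ function $K$ a *remainder* if $K$, $dK$ and $z\cdot\partial_zK$ are bounded.

**Lemma 5.** *Let $G(x,v)$ be smooth and equal to $G^\infty$ plus a remainder. Assume $G^\infty$ is $C^1$, is homogeneous of degree two, and satisfies $(u,dG^\infty)\ne0$ for $z\neq0$. Let $\phi_t$ be a Hamiltonian isotopy of $W$, compactly supported away from $\partial B$. Write $\phi_t^*\lambda=\lambda+dh_t$ with $h_t$ compactly supported. Fix a bounded set of linear functions $l(v)$.*

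*Then there are new fibre variables $\theta,\beta$ and a continuous family of smooth functions*
$$G^t=G-\theta\cdot\beta+K^t,$$
*where $K^t$ is a remainder vanishing for $t=0$ and near $\partial B$, with the following property. For each $l$, the fibre-critical points of $G^t-l$ correspond bijectively to those of $G-l$. The correspondence preserves $v$ and transversality, replaces the image $p\in W$ by $\phi_t(p)$, and satisfies $EG^t=EG+h_t(p)$.*

*Proof.* By fragmentation, $\phi_t$ is a finite composition of arbitrarily $C^1$-small isotopies, each supported over one of finitely many fixed charts. The conclusion preserves the hypotheses on $G$, so it suffices to treat one factor.

Such a factor is described by compactly supported functions $S=S_t(x,\pi)$ through
$$\phi_t(x+\partial_\pi S,\ \pi)=(x,\ \pi+\partial_xS).$$
We may assume that $|\partial_\pi S|<\epsilon$ and that the support stays $2\epsilon$ away from the edge of the chart. Let $\bar\beta$ be $\beta$ times a cutoff equal to $1$ for $|\beta|\le\epsilon$ and $0$ for $|\beta|\ge2\epsilon$. Put
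$$A=\int_0^1\partial_xG(x+s\bar\beta,v)\,ds,\qquad G^t=G-\theta\cdot\beta+\chi(v)\,S(x,\theta+A).\tag{3}$$
Here $\chi$ is a bump function with $|d\chi|\le1$, equal to $1$ on a large ball. The last term has bounded support in $(x,v,\theta)$ and is independent of $\beta$ for $|\beta|\ge2\epsilon$. So it is a remainder.

The equation $\partial_\theta G^t=0$ forces $|\beta|<\epsilon$. In that region, the substitution $\pi=\theta+A$ gives
$$G^t=G(x+\beta,v)-\pi\cdot\beta+\chi(v)S(x,\pi).$$
At a fibre-critical point of $G^t-l$ with $(x,\pi)\in\operatorname{supp}S$, both $\partial_xG=\pi$ and $\partial_vG=dl-S\,d\chi$ are bounded. The hypothesis on $G^\infty$ then bounds $v$ independently of $\chi$. So we may assume $\chi=1$ near all such points.

The fibre-critical equations become
$$\partial_vG(x+\beta,v)=dl,\qquad\pi=\partial_xG(x+\beta,v),\qquad\beta=\partial_\pi S.$$
They give the stated correspondence. The difference $EG^t-EG$ is a compactly supported function of $p$ alone, with differential $\phi_t^*\lambda-\lambda$. Hence it equals $h_t$. ∎

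Without cutoffs, formula (3) also applies to quadratic forms $G$ and $S$. It then lifts a compact family of paths of linear symplectic maps to a family of quadratic generating functions. The lift is $G-\theta\cdot\beta$ wherever the path is constant.

*Proof of Theorem 4.* Cut off $g$ inside the collar and subtract its differential from $P$. It can be added back at the end. So assume that $P$ is the zero section, with $f=0$ and constant framing, over a collar of $\partial B$.

**Step 1: a generating function near its critical set.** Choose a proper embedding of $P$ in some $\mathbb R^k$, homogeneous of degree one for $\delta_\mu$ at infinity. Multiply it by a function of $b$ that vanishes near $\partial B$ and equals $1$ outside the collar. Call the result $e$. Then $(x,e)$ properly embeds $P$ as a submanifold $\Sigma\subset B\times\mathbb R^{n+k}$, conical at infinity.

Work first over a large compact part of $P$. Write the framing as $T_t$, with $T_1=TP$ and $T_0$ transverse to the vertical. Choose isomorphisms $j_t:T_t\to TP$ that are the identity for $t=1$ and over the collar. Consider the isotropic subspaces
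$$I_t=\{(a,\ de(j_ta),\ 0):a\in T_t\}\subset TW\oplus T^*\mathbb R^k .$$
They meet both the vertical and $\mathbb R^k_v$ trivially. These two subspaces therefore reduce to Lagrangian subspaces $V_t$ and $H_t$ of $N_t=I_t^\omega/I_t$. A Lagrangian in $N_t$ transverse to both gives an element $\ell_t\in\mathcal A(T_t)$ that contains $I_t$ and is transverse to the vertical.

Such an $\ell_0$ exists. Indeed, $T_0$ is the graph of a quadratic form $Q(\dot x)$, and on $I_0$ we have $\dot v=L\dot x$ for a linear map $L$. Take the graph of
$$Q(\dot x)+q(\dot v-L\dot x),\qquad q=\tfrac12|v|^2.$$
Scaling $L$ to zero joins $\ell_0$ to $T_0\oplus\Gamma_q$ within $\mathcal A(T_0)$, through subspaces transverse to the vertical.

The bundle $H_0$ is trivial. So is $V_0$, since it has a common complement with $H_0$. Thus we can identify $(N_t,V_t)$ with $T^*\mathbb R^k$ and its vertical. Write $H_t=g_tH_0$ for paths $g_t$ of symplectic matrices, with $g_t=1$ for $t=0$ and near $\partial B$.

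Let $\bar\ell_0\subset N_0$ be the reduction of $\ell_0$. The linear version of (3) gives quadratic generating functions for $g_t\bar\ell_0$. Since $g_t\bar\ell_0$ is transverse to $H_t$, their graphs are transverse both to the vertical and to the sum of $H_t$ with the new zero section. So we obtain $\ell_t$ for all $t$, after replacing $e$ by $(e,0)$ and $q$ by $q-\theta\cdot\beta$.

Extend $\ell_1$ over $P$ by dilation and smooth it. Choose a conical function $F_0$, equal to $q$ near $\partial B$, such that $\Gamma_{F_0}$ contains the points $(p,e(p),0)$, is tangent to $\ell_1$ there, and has primitive $f$ there. These are consistent affine conditions on its 2-jet along $\Sigma$. They can be met using a tubular neighbourhood and a partition of unity.

Near $\Sigma$, the function $F_0$ generates $P$. The pair $(F_0,q)$ is compatible with the framing, because $\ell_t$ and $T_t\oplus\Gamma_q$ both lie in the contractible space $\mathcal A(T_t)$. The full fibre-critical set is $\Sigma\sqcup\Sigma'$, where $\Sigma'$ is closed, conical at infinity, and away from $\partial B$. We must remove $\Sigma'$.

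**Step 2: doubling.** Choose an odd smooth function $D(w)$ with $0<D'(w)\le|w|$ for $w\ne0$, and $D'(w)=|w|$ for $|w|\ge\frac14$. Then $D=O(w^3)$ at $0$, and
$$|2ED(w)|=|2D-wD'|\le|w|/4.\tag{4}$$
Choose also:

- $\chi(b,z)\in[0,1]$, homogeneous of degree zero at infinity, equal to $1$ on $\Sigma'$ and $0$ near $\Sigma$ and $\partial B$;
- $\nu(z)\ge1$, equal to $|z|$ at infinity;
- a nondecreasing $\kappa$, equal to the identity on $[-2,2]$ and locally constant at infinity.

Add a fibre variable $w$ and put
$$G=F_0+\epsilon\big(D(w)+2\chi\nu^2\kappa(w/\nu)\big).$$

Let $|a|\le1$. At a fibre-critical point of $G-\epsilon aw$ we have $D'(w)+2\chi\nu\kappa'(w/\nu)=a$. Hence $|w|\le1$ and $\chi\le\frac12$. The remaining equation is
$$\partial_vF_0+2\epsilon w\,\partial_v(\chi\nu)=0.$$
By homogeneity, $\partial_v(\chi\nu)$ is bounded, and $|\partial_vF_0|$ has a positive lower bound on $\operatorname{supp}\chi\cap\{\chi\le\frac12\}$. For small $\epsilon$, the fibre-critical set of $G-\epsilon aw$ is therefore exactly $\Sigma\times\{D'(w)=a\}$.

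The function $G$ differs by a remainder from the $C^1$ homogeneous function
$$G^\infty=F_0^\infty+\epsilon\big(\tfrac12w|w|+2\chi^\infty|z|^2\kappa(w/|z|)\big),$$
where in this formula $z=(u,v)$ and $\chi^\infty$ is the homogeneous part of $\chi$. Away from the origin, $\partial_wG^\infty=0$ forces $w=0$ and $\chi^\infty=0$. So the fibre-critical points of $G^\infty$ lie on the asymptotic cone of $\Sigma$ and map into $P^\infty$. In particular, Lemma 5 applies to $G$.

**Step 3: shrinking the primitive.** Since $P$ is embedded, $f$ extends to a function $H$ on $W$, compactly supported away from $\partial B$. Let $\Theta_t$ be the flow of $Z_H$, which preserves $P$. Then $\phi_t=\delta_{e^{-t/2}}\circ\Theta_t$ is a compactly supported Hamiltonian isotopy, with $h_t=e^{-t}H\circ\Theta_t-H$. It carries $(P,f)$ to $P_t=\delta_{e^{-t/2}}P$ with its dilated primitive $f_t$.

Choose $t_1$ with $|f_{t_1}|<\epsilon/8$. Apply Lemma 5 on $[0,t_1]$, with $l=\epsilon aw$ and $|a|\le1$. The fibre-critical points of $G^t-\epsilon aw$ are then the pairs $(p,w)$ with $p\in P_t$ and $D'(w)=a$. At these points
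$$EG^t=f_t(p)+\epsilon\,ED(w).\tag{5}$$

**Step 4: undoubling.** Add one more fibre variable $y$. With $z$ denoting all the previous variables, including $w$, put
$$F^t=\psi(y)^2\,G^t\big(b,z/\psi(y)\big)-\epsilon yw .$$
Let $a=y/\psi\in[-1,1]$ and $\omega=w/\psi$. A point is critical in the fibre variables other than $y$ exactly when $(b,z/\psi)$ is fibre-critical for $G^t-\epsilon aw$. At such a point $D'(\omega)=a$, and (5) gives
$$\partial_yF^t=\psi\cdot\big(2\psi'f_t(p)+2\epsilon\psi'ED(\omega)-\epsilon\omega\big).\tag{6}$$

Take $t=t_1$ and write $F=F^{t_1}$. If $\psi'\ne0$, then $|a|\ge\frac12$, so $|\omega|\ge\frac12$. By (4) and the choice of $t_1$, the first two terms in the bracket have total size at most $\frac34\epsilon|\omega|$. So (6) is nonzero. If $\psi'=0$, then (6) vanishes only for $\omega=0$, which forces $y=0$.

Thus the fibre-critical set of $F$ is a single copy of $P_{t_1}$, lying in $\{y=w=0\}$.

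For every $t$, near $y=0$ the function $F^t$ is obtained from $G-\epsilon yw$ by formula (3). Near $\Sigma\times0$, the latter function is $F_0-\epsilon yw+O(w^3)$. So the germs of $F^t$ along these copies of $P_t$ form a continuous family of transverse generating functions. At $t=0$ the 2-jet is that of $F_0-\theta\cdot\beta-\epsilon yw$.

We now check the behaviour at infinity. Write $G^{t_1}=G_1^\infty+K_1$, where $G_1^\infty=G^\infty-\theta\cdot\beta$ and $K_1$ is a remainder. Put
$$F^\infty=G_1^\infty-\epsilon yw+y^2K_1(b,z/|y|).$$
The last term has first derivatives $O(|y|)$ as $y\to0$, so $F^\infty$ is $C^1$. The difference $F-F^\infty$ vanishes for $|y|\ge\frac32$ and is bounded in $C^1$. By homogeneity, $F^\infty$ has no fibre-critical point with $y\ne0$. Those with $y=0$ are fibre-critical for $G_1^\infty$, so away from the origin they map into $P^\infty$.

**Step 5: the boundary.** Over a collar of $\partial B$ we have
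$$F=q-\theta\cdot\beta+\epsilon\big(\psi^2D(w/\psi)-yw\big).$$
Multiply the term $\psi^2D(w/\psi)$ by a function $\chi_1(b)\in[0,1]$ that vanishes near $\partial B$ and equals $1$ outside this collar. In the collar,
$$\partial_yF=\epsilon\psi\,(2\chi_1\psi'ED(\omega)-\omega).$$
By (4) this vanishes only for $w=0$, and then $\partial_wF=-\epsilon y$. So the fibre-critical sets of $F$ and $F^\infty$, their images in $W$, and the 2-jet of $F$ along its critical set are unchanged.

Finally, rescale by $F\mapsto\mu^2F(b,z/\mu)$, with $\mu=e^{t_1/2}$, so that $F$ generates $P$. Replace $q$ by $q-\theta\cdot\beta-\epsilon yw$. The rescaled germs of the $F^t$, together with Step 1, show compatibility with the framing. ∎

## 5. Proof of Theorem B

We verify (†). Let $P$ be a small admissible brane equal to a graph $\Gamma_g$ near $\partial B$. After stabilizing, assume $n\ge1$.

Take $(F,q)$ from Theorem 4. After adding squares and changing fibre coordinates linearly, we may assume $q=\frac12\sum_{i=1}^k\varepsilon_{n+i}v_i^2$. Let $R_1$ be given by Proposition 3. Let $A_0$ be the $k$-fold stabilization of $P$. It meets $\{\eta=0\}$ in $P\times0$, and agrees with $P\times\Gamma_q$ near that set.

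To make $F$ conical, put
$$F_R=m^2F(b,z/m)=F^\infty+m^2K(b,z/m),\qquad m=\psi(|z|/R).$$
This function is conical and equals $F$ on $|z|\le R/2$. On $|z|\ge R/2$ we have $m\le2|z|/R$ and $|dm|\le1/R$. Hence, there,
$$|\partial_b(F_R-F^\infty)|=O(|z|^2/R^2),\qquad|\partial_z(F_R-F^\infty)|=O(|z|/R).$$

Dilate a fibre-critical point of $F_R$ in this region to $|z|=1$. For large $R$, compactness shows that it lies uniformly close to a fibre-critical point of $F^\infty$, and that their images in $W$ are close. The latter images form a compact subset of $P^\infty$, disjoint from $\mathfrak S$. So for large $R$, all fibre-critical points with $|z|\ge R/2$ map into $\{\rho>R_1\}\setminus\mathfrak S$.

Near $\partial B$ we have $F_R=m^2g(b,u/m)+q(v)$, so
$$\partial_{v_i}F_R=\varepsilon_{n+i}v_i+2m\,\partial_{v_i}m\cdot(Eg)(b,u/m),\qquad|m\,\partial_{v_i}m|\le2|v_i|/R^2.$$
Also $F_R(b,u,0)=g(b,u)$ for large $R$, since $g$ is conical. Thus $F_R$ satisfies (2) there for large $R$.

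Condition (2) is convex, and it implies that the fibre-critical set is $\{v=0\}$, with image $\Gamma_g$. We may therefore interpolate in the collar from $F_R$ to the $k$-fold stabilization of $g$. For large $R$, this does not change the germ along the fibre-critical set over $\{\rho\le R_1\}$.

Let $A_1$ be the resulting graph. It is admissible and has the same boundary as $A_0$. The hypotheses of Proposition 3 hold, so $A_0$ and $A_1$ are concordant rel boundary. By Lemma 1(c), we can make first the graph and then the concordance small. This proves (†). ∎

## 6. Proof of Theorem A

Now let $\Lambda$ be the zero section. By Theorem B it suffices to compute $\mathcal G$.

An object of $\mathcal G_n$ is a small conical function $F$ on $X\times\mathbb R^n$ such that $F^\infty$ has no critical point with $z\neq0$. A morphism is a *directed* path $F_t$, meaning that $\partial_tF_t^\infty>0$ at every critical point of $F_t^\infty$ with $z\neq0$.

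Cubes of morphisms are smooth collared families of directed paths. By smoothing, we may regard $\mathcal G_n$ as the topological category of directed Moore paths. Compact families are always taken to be conical outside a common ball.

By a partition of unity, a path is directed exactly when there is a dilation invariant vector field $Y_t$ on $X\times(\mathbb R^n\setminus0)$ with
$$\partial_tF_t^\infty+Y_tF_t^\infty>0.\tag{7}$$
We will use the following standard fact. An open subset of the product of a space with an affine space, having convex fibres, is weakly equivalent to its projection.

### The functor

Put $U_F=\{F^\infty>0\}\subset X\times\mathbb R^n$, regarded as a space over $X$. To make it strictly functorial, let $\mathcal P(F)$ be the space of directed Moore paths ending at $F$. The initial function may be any small conical function. This space is contractible by truncating paths. Let
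$$\mathcal U(F)=\{(\gamma,a)\in\mathcal P(F)\times(X\times\mathbb R^n):\gamma_{\rm initial}^\infty(a)>0\}.$$
Concatenation makes $\mathcal U$ a functor to spaces over $X$.

The inclusion $U_F\subset\mathcal U(F)$ by paths of length zero is a weak equivalence. Indeed, over a compact family choose $Y_t$ as in (7), and move $a$ along its flow while truncating $\gamma$. This also describes the effect of a morphism. It is the map $U_{F_0}\to U_{F_1}$ given by the flow of $Y_t$, with the homotopy over $X$ traced by that flow.

The same argument shows that $\mathcal U(F^\diamond)$ is naturally equivalent to
$$\mathcal U'(F)=\{(\gamma,a,y):\gamma\in\mathcal P(F),\ (\gamma^\diamond_{\rm initial})^\infty(a,y)>0\}.$$
Now use (2).

- If $\varepsilon_{n+1}=-$, shrinking $y$ retracts $\mathcal U'(F)$ onto $\mathcal U(F)$.
- If $\varepsilon_{n+1}=+$, expanding $y$ shows that $\mathcal U'(F)\subset(\mathcal U(F)\times\mathbb R)\cup\{y\ne0\}$ is a weak equivalence. The larger space is the fibrewise suspension $S_X\mathcal U(F)$, that is, the homotopy pushout of $X\leftarrow\mathcal U(F)\to X$.

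For a space $U$ over $X$, let $\mathsf c(U)$ be the cofibre of $\Sigma^\infty_{X,+}U\to\mathbb S_X$. Then $\mathsf c(S_XU)\simeq\Sigma\,\mathsf c(U)$ naturally. Let $p(n)$ be the number of plus signs among $\varepsilon_1,\dots,\varepsilon_n$. The functors
$$\mathsf M(F)=\Sigma^{-p(n)}\mathsf c(\mathcal U(F))$$
commute with stabilization up to natural equivalence. They therefore define a functor $\mathsf M$ on the sequential colimit $\mathcal G$. Its values are finite, because $X$ and $U_F$ have the homotopy types of finite complexes.

### Full faithfulness

Fix objects $F_0,F_1$ of $\mathcal G_n$, with $n\geq1$. Let $N=X\times S^{n-1}$, and put
$$A=\{F_0^\infty\ge0\}\cap N,\qquad O=\{F_1^\infty>0\}\cap N.$$
Let $\mathcal I(A,O)$ be the space of isotopies $\phi_t$ of $N$ with $\phi_0=\mathrm{id}$ and $\phi_1(A)\subset O$.

**Lemma 6.** *There is a weak equivalence $\mathcal G_n(F_0,F_1)\simeq\mathcal I(A,O)$, given by the flow of a field satisfying (7).*

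*Proof.* By Lemma 1(c) we may ignore smallness. The conical extensions of a family of homogeneous functions form a nonempty convex set. So the mapping space is equivalent to the space of directed paths of homogeneous functions from $F_0^\infty$ to $F_1^\infty$, parametrized by $[0,1]$.

Consider pairs $(F_t^\infty,Y_t)$ satisfying (7). This condition is open, and convex in each variable separately. So the mapping space is equivalent to the space of fields $Y_t$ that occur.

Let $\Phi_t$ be the flow of $Y_t$. The field occurs exactly when $F_0^\infty<F_1^\infty\circ\Phi_1$. Necessity follows from (7). For sufficiency, take
$$F_t^\infty=\big((1-t)F_0^\infty+tF_1^\infty\circ\Phi_1\big)\circ\Phi_t^{-1}.$$

Finally, $\Phi_t$ consists of an isotopy $\phi_t$ of $N$ and a positive radial factor $\mu_t$. The inequality reads $F_0^\infty<\mu_1^2\,F_1^\infty\circ\phi_1$ on $N$. It is convex in $\mu^2$, and it is solvable exactly when $\phi_1(A)\subset O$. ∎

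Stabilize $F_0,F_1$ a further $3j$ times, and use $N,A,O$ for the resulting spaces. Put $d=\dim X+n-1$, so that $\dim N=d+3j$. Let $v_-$ denote the $2j$ new variables with negative sign. Then $A'=A\cap\{v_-=0\}$ is a compact manifold with boundary, of dimension $d+j$.

By (2), shrinking $v_-$ defines a flow on $N$ that fixes $A'$, maps $A$ into itself, and eventually moves $A$ into any neighbourhood of $A'$. Precomposing isotopies with this flow shows that $\mathcal I(A,O)\subset\mathcal I(A',O)$ is a weak equivalence.

By isotopy extension, $\mathcal I(A',O)$ is equivalent to the first space in the sequence
$$\begin{aligned}\operatorname{hofib}\big(\mathrm{Emb}(A',O)\to\mathrm{Emb}(A',N)\big)&\to\operatorname{hofib}\big(\mathrm{Map}(A',O)\to\mathrm{Map}(A',N)\big)\\&\to\operatorname{hofib}\big(\mathrm{Map}(A',O)\to\mathrm{Map}(A',X)\big).\end{aligned}$$
The connectivity of each arrow tends to infinity with $j$. For the first, this is general position, since $\dim N-2\dim A'=j-d$. For the second, the fibre of $N\to X$ is a sphere of dimension $n+3j-1$, while $\dim A'=d+j$.

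The last space is the derived mapping space $\mathrm{Map}_{/X}(S_X^jU_{F_0},S_X^jU_{F_1})$, and the composite is the map induced by $\mathcal U$.

Next apply $\mathsf c$. The source $S_X^jU_{F_0}$ has homotopy dimension $j+O(1)$, and the homotopy fibres of the target over $X$ are $(j-2)$-connected. By the fibrewise Freudenthal theorem, the map to the space of maps
$$\mathsf c(S^j_XU_{F_0})\to\mathsf c(S^j_XU_{F_1})$$
under $\mathbb S_X$ is $(j-O(1))$-connected. Forgetting the structure under $\mathbb S_X$ is also $(j-O(1))$-connected, because the space $\mathrm{Map}(\mathbb S_X,\Sigma^j\mathsf c(U_{F_1}))$ is.

Letting $j\to\infty$ proves that $\mathsf M$ is fully faithful.

### Essential surjectivity

Every object of $\mathrm{Sp}^{\rm fin}_X$ is a desuspension of the suspension spectrum of a finite retractive space over $X$. Hence it has the form $\Sigma^{-p}\mathsf c(Y)$ for a finite complex $Y\to X$.

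Replace $(Y,p)$ by $(S_X^jY,p+j)$ for large $j$. Then $Y$ embeds in $X\times S^{3p-1}$, compatibly up to homotopy with its map to $X$. Choose a function with regular value $0$ that is positive exactly on the interior of a smooth regular neighbourhood of $Y$. Extend it to a conical function, and rescale to make it small. This is an object of $\mathcal G_{3p}$ with image $\Sigma^{-p}\mathsf c(Y)$.

### The zero section and the fibre

The zero section is the function $0$ at level $n=0$. Here $U_F=\emptyset$, so its image is $\mathbb S_X$.

A framed fibre $T_x^*X$ meets the zero section once, transversally. The construction of §5 therefore replaces it by the graph of a conical function $F$ with exactly one critical point, which is nondegenerate.

Since $z\cdot\partial_zF=2(F-EF)$ and $EF$ is bounded, radial deformation gives $\{F\ge-c\}\simeq X$ and $\{F\ge c\}\simeq U_F$ over $X$ for large $c$. The function $F^\infty$ has no critical points with $z\ne0$, so Morse theory applies to $F$. Thus $X$ is obtained from $U_F$, up to homotopy over $X$, by attaching one cell. Hence $\mathsf M(F)$ is a shift of $x_!\mathbb S$. This completes the proof of Theorem A. ∎
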